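\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{assumption}[subsubsection]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hh}{\mathfrak h}
\newcommand{\pp}{\mathfrak p}
\newcommand{\nn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\af}{\mathfrak a}
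\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\PM}{\mathcal P(M)}
\newcommand{\bs}{\backslash}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGL}{\operatorname{PGL}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Weakly spherical varieties and functional equations\\ of zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An open orbit of a subgroup $H\subset G$ on a flag variety $P\bs G$ gives rise to Dirichlet series which count arithmetic orbits. F.~Sato conjectured that they satisfy functional equations like those of Eisenstein series. We prove this in the regular case, where $H$ and its stabilizers on the open orbit are reductive, for every reductive group $G$ over a number field and every parabolic $P$ for which the series are defined. We obtain: (i) convergence, (ii) meromorphic continuation, and (iii) functional equations, with a necessary and sufficient geometric condition for two parabolics to be related by one. As an application, we continue the zeta function of integral binary quartic forms with invariant $I=0$.
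\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Goals}
Let $G$ be a reductive group over a number field, $P$ a parabolic subgroup and $H$ another subgroup. The space $H\bs G$ is \emph{weakly spherical} with respect to $P$ if $H$ has an open orbit on $P\bs G$. An arithmetic subgroup of $H$ acts on the rational points of this orbit. Counting its orbits by the size of the relative invariants, with the covolumes of the stabilizers as weights, gives Dirichlet series in several variables. When $P\bs G$ is a projective space, these are zeta functions of prehomogeneous vector spaces. When $H$ is compact at infinity, they are special values of Eisenstein series. F.~Sato \cite{S95,S97} introduced them in general, and conjectured that the analogy with Eisenstein series is a true one:
\begin{quote}
The zeta functions of a weakly spherical space are meromorphic, and satisfy functional equations which relate $P$ to associate parabolic subgroups.
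\end{quote}

We prove this under the hypotheses which, for projective space, are those of the theorem of M.~Sato and Shintani \cite{SS}. Namely, $H$ is reductive, its stabilizers on the open orbit are reductive, and the covolumes that serve as weights are finite. Nothing else is asked of $G$, $H$ or $P$. In particular $H$ need not be symmetric or spherical, and it may have infinitely many orbits on $P\bs G$.

The result (Theorems \ref{main} and \ref{series}) concerns the zeta integral $Z_P(\Phi,s)$ obtained by integrating over an arithmetic quotient of $H$ the terms of an Eisenstein series which belong to the open orbit. It converges in a cone, extends meromorphically to all $s$, and satisfies
\begin{equation}\label{introFE}
Z_P(\Phi,s)=Z_Q(M_{Q|P}(s)\Phi,s),
\end{equation}
where $M_{Q|P}(s)$ is Langlands' intertwining operator. Here $Q$ is any parabolic which is \emph{linked} to $P$, an algebraic condition (Definition \ref{deflinked}) that the opposite parabolic always satisfies. For a parabolic which is not linked to $P$ the equation is false (section \ref{secunlinked}). The Eisenstein series may also be induced from cusp forms, subject to a finiteness condition at infinity which holds for all spherical $H$.

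\subsection{Background on the methods}
Sato and Shintani apply the Poisson summation formula to a test function which vanishes on the singular set, and whose Fourier transform vanishes on the dual singular set. They produce such functions by applying a differential operator, whose effect on the zeta integral is multiplication by a $b$-function. F.~Sato extended the method to several variables \cite{S82} and to coefficients given by periods of automorphic forms \cite{S94}. He obtained functional equations for symmetric spaces of Chevalley groups \cite{S85} and for weakly spherical spaces of $\GL_n$ \cite{S98}, and related the local functional equation to intertwining operators on $\GL_n$ \cite{S02}. Convergence is already a serious matter in the linear case; see Saito \cite{Sai} and Finis and Lapid \cite{FL}.

The same integrals appear in the relative trace formula as open \emph{intertwining periods}. They were studied for Galois pairs by Jacquet, Lapid and Rogawski \cite{JLR,LR}, and for certain symmetric subgroups of inner forms of $\GL_n$ by Matringe, Offen and Yang \cite{MOY}. These works rely on truncation and on the description of the finitely many orbits of a symmetric subgroup. Zydor \cite{Zy} has defined a regularized period for every reductive $H$. However, the period of an Eisenstein series receives contributions from the other orbits too, and it does not by itself isolate the open one.

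\subsection{Translation operators and Eisenstein series}
We follow the plan of Sato and Shintani, with the functional equation of Eisenstein series in place of Poisson summation. The complement of the open orbit on $Q\bs G$ is the zero set of an invariant $F_Q$. Seen through the intertwining operator, multiplication by $F_Q$ becomes a differential operator on $P\bs G$. Its symbol, evaluated on the logarithmic derivative of a relative invariant, is non-zero exactly when $Q$ is linked to $P$. This replaces the non-vanishing of the $b$-function.

A product of such operators gives sections that vanish on the singular sets of all linked parabolics at once. The resulting Eisenstein series is integrable over $H$ in two opposite cones of parameters. Its exponents are affine functions of the parameter, so those which survive on $H$ must be constant and negative. Hence it is integrable for all parameters away from its poles, and its period continues all the zeta integrals simultaneously.

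\subsection{Comments and attributions}
The choice of test functions, and the removal of distributions supported on the singular set by a high power of the invariant, come from \cite{SS}; see \cite{Li} for a version with matrix coefficients. Shifting the parameter of an induced representation by tensoring with a finite-dimensional one is a device of Vogan and Wallach \cite{VW}. Van den Ban \cite{vdB} and Carmona and Delorme \cite{CD} used it for symmetric spaces. The definition of linked parabolics is modelled on Knop's description of the little Weyl group through the moment map \cite{Kn}.

We prove nothing about non-reductive $H$ or non-reductive stabilizers, so the conjecture is settled here in the regular case only. We also do not compute the gamma matrices or the residues.

\section{Elements of the theory of weakly spherical varieties}

\subsection{Invariants associated to an open orbit}
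By restriction of scalars we work over $\QQ$, with adeles $\AA=\RR\times\AA_\fin$. Let $H\subset G$ be connected reductive groups. Let $\beta$ be the trace form of a faithful representation of $G$. It is non-degenerate on the Lie algebra of an algebraic subgroup if and only if that subgroup is reductive. Thus $\gf=\hh\oplus\hh^\perp$, and we write $\pr$ for the projection to $\hh$.

Fix a Levi subgroup $M\ne G$, with split center $A_M$, and let $\PM$ be the set of parabolic $\QQ$-subgroups with Levi factor $M$. For $P=MN\in\PM$ we write $\bar P$ for the opposite, $Y_P=P\bs G$, and $2\rho_P$ for the character $\det\Ad|_\nn$. We drop the index $P$ when no confusion can arise. The space $\af_M^*=X^*_\QQ(M)\otimes\RR$ is identified through $\beta$ with the Lie algebra of $A_M(\RR)$, so that $s(X)=\beta(s,X)$ for $X\in\pp$. An element $s\in\af^*_{M,\CC}$ is \emph{nonsingular} if no root of $A_M$ vanishes on it.

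The characters $|\chi(p)|$ of $P(\AA)$ extend to a family $|p|^s$. We extend these to right $K$-invariant functions $|g|^s$ on $G(\AA)$, where $K=K_\infty K_\fin$ is a maximal compact subgroup in good position.

Let $V=\wedge^{\dim N}\gf$, with the right action $vg=\Ad(g^{-1})v$, and let $v_P$ span $\wedge^{\dim N}\nn$. The form $\beta(\pr X,\pr X')$ induces an $H$-invariant symmetric bilinear form $q$ on $V$. Put
\[
F_P(g)=q(v_Pg,v_Pg).
\]
This function is right $H$-invariant, and transforms on the left under $P$ by the character $-4\rho_P$.

\begin{lemma}\label{disc}
$F_P(g)\ne0$ if and only if the $H$-orbit of $y=Pg$ is open and its stabilizer $H_y$ is reductive.
\end{lemma}
\begin{proof}
The orbit is open if and only if $\pr$ is injective on $\Ad(g^{-1})\nn=(\Ad(g^{-1})\pp)^\perp$. The image of this space is the orthogonal complement of $\hh_y$ in $\hh$. The Gram determinant $F_P(g)$ is therefore non-zero exactly when the orbit is open and $\beta$ is non-degenerate on $\hh_y$.
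\end{proof}

We write $G_P^\circ=\{F_P\ne0\}$ and $Y_P^\circ=P\bs G_P^\circ$.

\begin{definition}
$P$ is \emph{admissible} if $Y_P^\circ$ is non-empty and, for every $y\in Y_P^\circ(\QQ)$, the identity component of $H_y$ has no non-trivial $\QQ$-character.
\end{definition}

The second condition says that the arithmetic quotients of $H_y$ have finite volume. It is automatic if $H_y$ is finite or semisimple.

Let $P$ be admissible and fix $\gamma_0\in G_P^\circ(\QQ)$. The $\QQ$-characters of $P$ which are trivial on $P\cap\gamma_0H\gamma_0^{-1}$ form a subgroup $\Lambda$ of finite index. For $\chi\in\Lambda$ define the invertible function $F_\chi$ on $G^\circ_P$ by $F_\chi(p\gamma_0h)=\chi(p)$. The functions $|F_\chi|$ on $G_P^\circ(\RR)$ extend multiplicatively to a family $\Delta^s$, $s\in\af^*_{M,\CC}$, with
\[
\Delta^s(pgh)=|p|^s\Delta^s(g).
\]
Call $\chi\in\Lambda$ \emph{ample} if $F_\chi$ is regular on $G$ and vanishes outside $G_P^\circ$. For any $\chi_0\in\Lambda$, the character $\chi_0-4n\rho$ is ample and nonsingular when $n$ is large and divisible, since $F_{-4n\rho}$ is a multiple of $F_P^n$. Such characters are thus Zariski dense in $\af^*_{M,\CC}$.

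We say that $s$ is \emph{sufficiently $P$-positive} if $\Re s=t\rho_P+s_0$ with $t>c(1+|s_0|)$, for a large enough constant $c$. Put $\hgt(g)=|g|^{-2\rho}$; it is comparable to the adelic norm of $v_Pg$.

\begin{lemma}\label{bounds}
For $\gamma\in G_P^\circ(\QQ)$ and $h\in H(\AA)$ we have $\hgt(\gamma h)\gg1$. Given $T$, for sufficiently $P$-positive real $s$ we have, locally uniformly in $s$,
\[
|\gamma h|^{s+\rho}\ll\hgt(\gamma h)^{-T},\qquad
\Delta^{-s-\rho}(k)\ll|F_P(k)|^T\quad(k\in K_\infty\cap G_P^\circ).
\]
\end{lemma}
\begin{proof}
If $\chi$ is ample then $F_\chi$ is bounded on $K_\infty$. Moreover $1=|F_\chi(\gamma h)|_\AA\ll|\gamma h|^\chi$, by the product formula and the Iwasawa decomposition. Apply this to $\chi=\pm\chi_0-4n\rho$, where $\chi_0$ is zero or runs over a basis of $\Lambda$.
\end{proof}

\subsection{Linked parabolic subgroups}
Let $P$ be admissible and $g\in G_P^\circ(\CC)$. We have $\pp+\Ad(g)\hh=\gf$, and every $s$ vanishes on $\pp\cap\Ad(g)\hh$. Hence there is a unique $\eta\in s+\nn$ orthogonal to $\Ad(g)\hh$. Put
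\[
\xi_s(g)=\Ad(g^{-1})\eta\in\hh^\perp .
\]
This is linear in $s$, left $P$-invariant and $H$-equivariant, so its values form a single $H(\CC)$-orbit $\OO_P(s)$. It is the logarithmic derivative of $\Delta^s$: for the right action of $X\in\gf$,
\begin{equation}\label{dlog}
X\Delta^s=\beta(\xi_s,X)\Delta^s .
\end{equation}

If $s$ is nonsingular then $\eta=\Ad(n)s$ for a unique $n\in N$, and we put $x_s(g)=n^{-1}g$. Thus $\xi_s(g)=\Ad(x_s(g)^{-1})s$. This element determines the coset $Mx_s(g)$. It follows that $x_s(pgh)\in Mx_s(g)h$, and that $\dim\OO_P(s)=\dim Y_P$.

\begin{definition}\label{deflinked}
$Q\in\PM$ is \emph{linked} to $P$ if there are a nonsingular $s$ and an $x\in G(\CC)$ such that
\[
\Ad(x^{-1})s\in\hh^\perp,\qquad F_P(x)F_Q(x)\ne0 .
\]
\end{definition}

\begin{proposition}\label{linked}
Let $P$ be admissible.
\begin{enumerate}
\item If $Q$ is linked to $P$, then $Q$ is admissible. For $s$ in a dense Zariski open set, $F_Q\circ x_s$ vanishes nowhere on $G_P^\circ$, the map $Pg\mapsto Qx_s(g)$ is an $H$-isomorphism $Y_P^\circ\to Y_Q^\circ$, and $\OO_P(s)=\OO_Q(s)$.
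\item If $Q$ is admissible and $\OO_P(s)=\OO_Q(s)$ for one nonsingular $s$, then $Q$ is linked to $P$. Linking is therefore an equivalence relation on admissible parabolics.
\item $\bar P$ is linked to $P$, and $\OO_P(s)$ is closed for a Zariski dense set of nonsingular $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The condition $F_Q(x_s(g))\ne0$ is open in $s$ and independent of $g$. It holds for the $s$ of the definition, where $x_s(x)=x$. Under this condition the map is an equivariant surjection onto $Y_Q^\circ$. Suppose that $x=x_s(g)$ and $x'=x_s(g')$ have the same image. Then $\Ad(x^{-1})s-\Ad(x'^{-1})s$ lies in $\Ad(x^{-1})\nn_Q\cap\hh^\perp$, which is zero. So $Mx=Mx'$, and the map is an isomorphism. Taking $s$ rational, we see that $Q$ is admissible. The equality of orbits follows from the uniqueness of $\eta$.

(2) A common element of the two orbits is $\Ad(x^{-1})s=\Ad(x'^{-1})s$ with $x\in G_P^\circ$ and $x'\in G_Q^\circ$, and then $Mx=Mx'$.

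(3) Choose a maximal compact subgroup of $G(\CC)$ containing one of $H(\CC)$. The corresponding conjugation $\tau$ preserves $H(\CC)$. Let $\chi$ be ample and nonsingular. Write $F_\chi(g)=u(vg)$, where $v$ is a $P$-eigenvector of weight $\chi$ in a finite-dimensional right $G$-module and $u$ is an $H$-invariant linear form. Give the module a hermitian product invariant under the compact group.

The function $|F_\chi(g)|/\|vg\|$ on $Y_P(\CC)$ attains its maximum at a point $Px$ of the open orbit. A parabolic is opposite to its image under $\tau$, so we can choose $x$ with $\tau(x^{-1}Px)=x^{-1}\bar Px$. The linear form $X\mapsto(vxX,vx)/\|vx\|^2$ is given by $\chi$ on $\Ad(x^{-1})\pp$. It vanishes on $\Ad(x^{-1})\nn_{\bar P}$, because the adjoint of $X$ is $-\tau X$. So it equals $\beta(\Ad(x^{-1})\chi,X)$. It vanishes on $\hh$, since $\|vxh\|\ge\|vx\|$ for all $h\in H(\CC)$. Hence $\xi=\Ad(x^{-1})\chi$ lies in $\hh^\perp$.

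Applying $\tau$, we see that the orbit of $\bar Px$ is open with reductive stabilizer. By Lemma \ref{disc}, $\bar P$ is linked to $P$. Finally, $\xi$ is central in a $\tau$-stable Levi subalgebra, so $[\xi,\tau\xi]=0$. Thus $\xi$ is a critical point of the norm on its orbit, which is closed by the Kempf--Ness theorem \cite{KN}.
\end{proof}

\subsection{Rational points on the open orbit}
Let $A$ be a maximal $\QQ$-split torus of $H$, and $\af$ the Lie algebra of $A(\RR)$. For $\lambda\in\af$ put $\delta(\lambda)=\frac12\sum_\alpha|\alpha(\lambda)|$, the sum being over the weights of $A$ in $\hh$, with multiplicities. By reduction theory, there is a compact $\Omega\subset H(\AA)$ such that
\begin{equation}\label{siegel}
\int_{H(\QQ)\bs H(\AA)}|\phi|\ll\int_{\af}e^{-\delta(\lambda)}\sup_{\omega\in\Omega}|\phi(e^\lambda\omega)|\,d\lambda
\end{equation}
for all continuous $\phi$ on the quotient.

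\begin{theorem}\label{count}
If $P$ is admissible, there are $\kappa,\epsilon>0$ such that for all $\lambda\in\af$ and $B\ge2$,
\[
\#\{y\in Y_P^\circ(\QQ)\mid\hgt(ye^\lambda)\le B\}\ll B^\kappa e^{\delta(\lambda)-\epsilon|\lambda|}.
\]
\end{theorem}

\begin{proof}
Choose rational coordinates $x_j$ on $V$ with $x_j(ve^\lambda)=e^{\chi_j(\lambda)}x_j(v)$. Let $\hat Y\subset V\smallsetminus\{0\}$ be the cone over $Y_P$, a smooth variety. It is enough to count integral $x\in\hat Y$ with $q(x,x)\ne0$ and $|x_j|\le Be^{-\chi_j(\lambda)}$, and we may fix the set $S=\{j\mid x_j\ne0\}$.

If such an $x$ exists then $\chi_j(\lambda)\le\log B$ for $j\in S$. By Hoffman's bound for linear inequalities \cite{Ho}, $\lambda$ is then within $O(\log B)$ of the cone $\{\chi_j\le0,\ j\in S\}$. At the cost of replacing $B$ by a power, we may assume that $\lambda$ lies in this cone.

The limit $x^0=\lim_{t\to\infty}xe^{t\lambda}$ now exists; it retains the coordinates with $\chi_j(\lambda)=0$. Since $q(x^0,x^0)=q(x,x)\ne0$, it represents a point $y^0\in Y_P^\circ(\QQ)$. There are at most $(3B)^{\dim V}$ possibilities for $x^0$, so we fix it.

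Choose a set $I$ of indices such that $(x_i)_{i\in I}$ are local coordinates on $\hat Y(\RR)$ at $x^0$. The numbers $\chi_i(\lambda)$, $i\in I$, are the eigenvalues of $\lambda$ on the tangent space at $x^0$. We claim that $x$ is determined by its coordinates $x_i$ with $i\in I$ and $\chi_i(\lambda)<0$. Indeed, the other coordinates indexed by $I$ are those of $x^0$. So if $x$ and $x'$ agree in these coordinates, then $xe^{t\lambda}$ and $x'e^{t\lambda}$ have the same local coordinates and tend to $x^0$, and they must coincide.

The number of $x$ is therefore at most $\prod 3Be^{-\chi_i(\lambda)}$, the product being over these indices. The tangent space is the sum of $\RR x^0$ and $\hh/\hh_{y^0}$. As $H$ and $H_{y^0}$ are reductive, the product is
\[
\ll B^{\dim V}e^{\delta(\lambda)-\delta_0(\lambda)},
\]
where $\delta_0(\lambda)$ is half the sum of the absolute values of the eigenvalues of $\lambda$ on $\hh_{y^0}$.

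Let $A'\subset A$ be the identity component of the stabilizer of $x^0$; its Lie algebra contains $\lambda$. No non-trivial subtorus of $A'$ is central in the identity component of $H_{y^0}$, by admissibility. Hence $\delta_0$ is a norm on the Lie algebra of $A'$. Only finitely many such norms occur: $A'$ depends only on which coordinates of $x^0$ vanish, and its weights in $\hh_{y^0}$ are among its weights in $\hh$. Thus $\delta_0(\lambda)\ge\epsilon|\lambda|$ with a uniform $\epsilon>0$.
\end{proof}

\section{Zeta integrals and Dirichlet series}

\subsection{Formalism of zeta integrals}
Let $\sigma=\sigma_\infty\otimes\sigma_\fin$ be the space of smooth vectors of an irreducible subrepresentation of $L^2(A_M(\RR)^0M(\QQ)\bs M(\AA))$. We assume that it consists of bounded functions. This holds if $\sigma$ is cuspidal, or if $\sigma_\infty$ is finite-dimensional.

Let $I_P(s)$ and $I_{P,\fin}(s)$ be the smooth representations of $G(\RR)$ and $G(\AA_\fin)$ obtained by normalized induction from $\sigma_\infty|\cdot|^s$ and $\sigma_\fin|\cdot|^s$. We identify the spaces for different $s$ by restriction to $K$. A vector $\Phi=f\otimes\varphi$ of their tensor product is regarded as a function on $N(\AA)M(\QQ)\bs G(\AA)$. By the closed graph theorem,
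\begin{equation}\label{sup}
|\Phi(g)|\le|g|^{\Re s+\rho}\sup_{k\in K_\infty}\nu(f(k))
\end{equation}
for a continuous seminorm $\nu$ on $\sigma_\infty$ depending on $\varphi$. The standard intertwining operator, for $Q\in\PM$, factors as
\[
M_{Q|P}(s)=J_{Q|P}(s)\otimes M^\fin_{Q|P}(s).
\]

Let $H^+$ be the identity component of $H(\RR)$. Fix an open compact $K_H\subset H(\AA_\fin)\cap K_\fin$ and put $\Gamma=H(\QQ)\cap H^+K_H$. All vectors $\varphi$ will be $K_H$-invariant. For admissible $P$ the \emph{zeta integral} is
\begin{equation}\label{defZ}
Z_P(\Phi,s)=\int_{\Gamma\bs H^+}\ \sum_{\gamma\in P(\QQ)\bs G_P^\circ(\QQ)}\Phi(\gamma h)\,dh .
\end{equation}
The corresponding integral over $H(\QQ)\bs H(\AA)$ is a finite sum of such integrals.

Let $Y_i=Pg_iH^+$ be the finitely many $H^+$-orbits in $Y_P^\circ(\RR)$. Multiplying $g_i$ by an element of $A_M(\RR)^0$, we arrange that $\Delta^s(g_i)=1$ for all $s$. The stabilizer $H_i\subset H^+$ of $Pg_i$ acts on $\sigma_\infty$ through $g_iH_ig_i^{-1}\subset P(\RR)$. Let
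\[
\LL_P=\bigoplus_i\Hom_{H_i}(\sigma_\infty,\CC)
\]
be the sum of the spaces of continuous invariant forms.

\begin{assumption}\label{finite}
The space $\LL_P$ is finite-dimensional.
\end{assumption}

This is trivially true if $\sigma_\infty$ is finite-dimensional, which is the case relevant to Sato's conjecture. If $H$ is spherical in $G$, then the stabilizers are spherical in $M$, and the assumption holds for every $\sigma$ by \cite{KO}. If $Q$ is linked to $P$ then $\LL_Q\simeq\LL_P$. Indeed, for rational $s$ in Proposition \ref{linked}(1) and $x=x_s(g_i)$, both $Px$ and $Qx$ have stabilizer $H^+\cap x^{-1}Mx$.

\begin{theorem}\label{main}
Let $P$ be admissible and satisfy Assumption \ref{finite}, and let $\Phi$ be $K_\infty$-finite.
\begin{enumerate}
\item The integral \eqref{defZ} converges absolutely for sufficiently $P$-positive $s$.
\item It extends to a meromorphic function on $\af^*_{M,\CC}$.
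\item The functional equation \eqref{introFE} holds for every $Q$ linked to $P$, and in particular for $Q=\bar P$.
\item Let $Q$ be admissible and satisfy Assumption \ref{finite}. If $Q$ is not linked to $P$, then \eqref{introFE} holds for all $\Phi$ only if both sides vanish identically.
\end{enumerate}
\end{theorem}

To pass to Dirichlet series, define for $\ell=(\ell_i)\in\LL_P$ the \emph{local zeta integral}
\[
z_{P,s}(\ell)(f)=\sum_i\int_{H_i\bs H^+}\ell_i(f(g_ih))\,dh .
\]
We will see that, for sufficiently $P$-positive $s$, there is a unique $\zeta_P(\varphi,s)\in\LL_P$ with
\begin{equation}\label{factor}
Z_P(f\otimes\varphi,s)=z_{P,s}(\zeta_P(\varphi,s))(f)\qquad\text{for all }f\in I_P(s).
\end{equation}
If $\sigma_\infty$ is trivial, unfolding \eqref{defZ} shows that its components are
\begin{equation}\label{dirichlet}
\zeta_{P,i}(\varphi,s)=\sum_{y=P\gamma\in(Y_i\cap Y_P(\QQ))/\Gamma}\vol(\Gamma_y\bs H^+_y)\,\varphi(\gamma)\,\Delta^{s+\rho}(\gamma).
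\end{equation}
Here $H_y^+$ is the stabilizer in $H^+$, with the measure transported from $H_i$. As $\sigma$ ranges over the representations trivial on $M(\RR)^0$, finite combinations of such series give Sato's series for all congruence subgroups.

\begin{theorem}\label{series}
Under the same hypotheses, $\zeta_P(\varphi,s)$ extends meromorphically to $\af^*_{M,\CC}$. If $Q$ is linked to $P$, there is a meromorphic, generically invertible matrix $\gamma_{Q|P}(s):\LL_Q\to\LL_P$, depending only on the archimedean data, such that
\[
\zeta_P(\varphi,s)=\gamma_{Q|P}(s)\,\zeta_Q\big(M^\fin_{Q|P}(s)\varphi,s\big).
\]
\end{theorem}

Part (1) of Theorem \ref{main} is proved next, and part (4) in section \ref{secunlinked}. The remaining statements are proved in \S\ref{ssproof}.

\subsection{Convergence}\label{ssconv}
\begin{proposition}\label{decay}
For sufficiently $P$-positive $s$, locally uniformly, and for $\omega$ in a compact subset of $H(\AA)$,
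\[
\sum_{\gamma\in P(\QQ)\bs G_P^\circ(\QQ)}|\Phi(\gamma e^\lambda\omega)|\ll e^{\delta(\lambda)-\epsilon|\lambda|}\sup_{k}\nu(f(k)).
\]
\end{proposition}
\begin{proof}
By \eqref{sup} and Lemma \ref{bounds} we must bound $\sum_y\hgt(ye^\lambda)^{-T}$ for a large $T$, and the heights are bounded below. Apply Theorem \ref{count} on dyadic intervals.
\end{proof}

Together with \eqref{siegel}, this proves Theorem \ref{main}(1). It also shows that $Z_P(f\otimes\varphi,s)$ is a continuous $H^+$-invariant form in $f$.

\begin{lemma}\label{localconv}
Given $T$, for sufficiently $P$-positive $s$ the integral $z_{P,s}(\ell)(f)$ converges absolutely, and is bounded by $\sup_{k\in K_\infty}|F_P(k)|^T\nu(f(k))$ for a continuous seminorm $\nu$, locally uniformly in $s$.
\end{lemma}
\begin{proof}
Let $k\in K_\infty$ with $Pk\in Y_i$, and write $g_ih=pk$. By the {\L}ojasiewicz inequality, we can choose $h$ so that $\|p\|$ is at most a constant times a fixed power of $|F_P(k)|^{-1}$. The same kind of bound holds for the density of the invariant measure on $Y_i$. We have
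\[
f(g_ih)=\Delta^{-s-\rho}(k)\,\sigma_\infty(p)f(k),
\]
and $\sigma_\infty$ has moderate growth. Now use Lemma \ref{bounds}.
\end{proof}

Let $I_P^c(s)\subset I_P(s)$ be the subspace of sections with compact support in $Y_P^\circ(\RR)$. On it $z_{P,s}$ is defined for all $s$. The groups $H^+$ and $H_i$ are unimodular, so Frobenius reciprocity shows that \emph{every continuous $H^+$-invariant form on $I_P^c(s)$ is $z_{P,s}(\ell)$ for a unique $\ell\in\LL_P$}.

Fix a smooth $\theta:\RR\to[0,1]$ which is $0$ near the origin and $1$ outside $[-1,1]$. Define cutoff functions on $Y_P(\RR)$ by $\theta_r(Pk)=\theta(F_P(k)/r)$. Their derivatives of order $m$ are $O(r^{-m})$. By reciprocity, \eqref{factor} holds on $I_P^c(s)$ for a unique $\zeta_P(\varphi,s)$, holomorphic in $s$. Applying it to $\theta_rf$ and letting $r\to0$ gives \eqref{factor} in general.

\section{The local functional equation}

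From now on, \emph{generic} means outside a countable union of proper analytic subsets of $\af^*_{M,\CC}$. We use two results of representation theory.
\begin{itemize}
\item For $R,R'\in\PM$, the operator $J_{R'|R}(s)$ is meromorphic in $s$ and continuous on smooth vectors \cite{VW}. For generic $s$ the representation $I_R(s)$ is irreducible and $J_{R'|R}(s)$ is an isomorphism; see \cite[Chapter 10]{Wa} and \cite{Re}. (The $\RR$-split center of $M$ may be larger than $A_M$. The exceptional set does not contain $\af^*_{M,\CC}$, because $M$ is the centralizer of $A_M$.)
\item The center of $U(\mm)$ acts through a finite-dimensional quotient on the tensor product of $\sigma_\infty$ with a finite-dimensional representation \cite{Ko}.
\end{itemize}

\subsection{$b$-functions}
An \emph{invariant operator of degree $m$} is a family of maps $D(s):I_P(s)\to I_P(s+\mu)$, with $\mu$ fixed, which commute with $H^+$ and have the form
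\[
D(s)f=\sum_ja_j(s)\,\psi_j\cdot(u_jf),\qquad\deg a_j+\deg u_j\le m .
\]
Here the $a_j$ are polynomials, the $\psi_j$ are regular functions on $G$, and $u_j\in U(\gf)$ acts on the right. If $P$ is admissible, the \emph{symbol} of $D$ is the function
\[
\sum a_j^{\rm top}(s)\,\psi_j(g)\,u_j^{\rm top}(\xi_s(g)).
\]
The sum is over the terms of degree exactly $m$, and $u_j^{\rm top}$ is viewed as a polynomial on $\gf$ through $\beta$.

\begin{lemma}\label{bfunction}
Let $P$ be admissible and satisfy Assumption \ref{finite}. There is an $\End(\LL_P)$-valued polynomial $b_D(s)$ of degree at most $m$ such that
\begin{equation}\label{bid}
z_{P,s+\mu}(\ell)\circ D(s)=z_{P,s}(b_D(s)\ell).
\end{equation}
This holds on $I^c_P(s)$ for all $s$, and on $I_P(s)$ for sufficiently $P$-positive $s$. The part of $b_D$ of degree $m$ acts on the $i$-th summand of $\LL_P$ by the value of the symbol at $g_i$.
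\end{lemma}

\begin{proof}
Multiplication by $\Delta^s$ is an $H^+$-isomorphism $I_P^c(0)\to I_P^c(s)$, compatible with the local zeta integrals. By \eqref{dlog}, $\Delta^{-s-\mu}D(s)\Delta^s$ is a polynomial in $s$ of degree at most $m$. Its coefficients are continuous $H^+$-endomorphisms of $I_P^c(0)$, so by reciprocity they act on $\LL_P$. This defines $b_D$.

The part of degree $m$ is multiplication by $\Delta^{-\mu}$ times the symbol. This function commutes with $H^+$, so it is constant on each $Y_i$, and we may evaluate it at $g_i$.

For general $f$, apply \eqref{bid} to $\theta_rf$. The sections $(1-\theta_r)f$ and $D(s)((1-\theta_r)f)$ are supported where $|F_P|\le r$, and are $O(r^{-m})$. By Lemma \ref{localconv} with $T>m$, their contributions tend to zero.
\end{proof}

\subsection{Translation operators}

\begin{proposition}\label{translation}
For each $Q\in\PM$ there are a non-zero polynomial $\pi_Q$ and invariant operators $D_Q=D_Q^R(s):I_R(s)\to I_R(s-4\rho_Q)$ of degree $\deg\pi_Q$, one for each $R\in\PM$, with the following properties.
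\begin{enumerate}
\item $D_Q^Q(s)$ is multiplication by $\pi_Q(s)F_Q$.
\item For generic $s$, the operator $J_{R'|R}(s-4\rho_Q)D_Q^R(s)$ is a non-zero scalar multiple of $D_Q^{R'}(s)J_{R'|R}(s)$.
\item If $R$ is admissible and $s$ is nonsingular, the symbol of $D_Q^R$ is $\pi_Q^{\rm top}(s)F_Q(x_s(g))$, where $x_s$ is formed with respect to $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be the space of bilinear forms on $V$, a left $G$-module containing $q$. Let $W=\bigoplus W_\mu$ be its decomposition under $A_M$, and let $e_Q$ be the linear form $w\mapsto w(v_Q,v_Q)$. Thus $F_Q(g)=e_Q(gq)$. The weight $\mu_Q=-4\rho_Q$ is the lowest one with respect to $Q$. Its weight space is a line, and $e_Q$ is the coordinate along this line.

Identify $I_R(s)\otimes W$ with $\Ind_R^G(\sigma_\infty|\cdot|^s\otimes W)$, by sending $f\otimes w$ to $g\mapsto f(g)\otimes gw$. Order the weights by a generic $R$-dominant coweight. The subspaces $W_{\ge\mu}$ are $R$-stable. They induce a filtration by subrepresentations, with graded pieces $\Ind_R^G(\sigma_\infty|\cdot|^s\otimes W_\mu)$.

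Let $\Theta$ be the Casimir operator of $\beta$ on the tensor product, minus the scalar by which it acts on $I_R(s)$. For dual bases $X_j,X^j$ of $\gf$,
\begin{equation}\label{casimir}
\Theta=2\sum X_j\otimes X^j+1\otimes\sum X_jX^j .
\end{equation}
On a representation induced from $R$, the Casimir operator of $G$ acts as that of $M$, minus $\beta(\rho_R,\rho_R)$. Hence on the piece of weight $\mu$, the operator $\Theta-2\beta(s,\mu)$ is induced by an operator on $\sigma_\infty\otimes W_\mu$ which does not depend on $s$ or $R$. By \cite{Ko} it is killed by a monic polynomial $r_\mu$. For $\mu=\mu_Q$ it is the scalar $\beta(\mu_Q,\mu_Q)$. Put
\[
\Pi=\prod_{\mu\ne\mu_Q}r_\mu\big(\Theta-2\beta(s,\mu)\big),\qquad
\pi_Q(s)=\prod_{\mu\ne\mu_Q}r_\mu\big(2\beta(s,\mu_Q-\mu)+\beta(\mu_Q,\mu_Q)\big).
\]
The image of $\Pi$ lies in the filtration step given by $W_{\ge\mu_Q}$, on which $e_Q$ is $R$-equivariant. So $e_Q\circ\Pi$ is a $G(\RR)$-map $I_R(s)\otimes W\to I_R(s+\mu_Q)$. Define
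\[
D_Q^R(s)f=e_Q\big(\Pi(f\otimes q)\big).
\]
By \eqref{casimir} and the invariance of $q$, this is an invariant operator of degree $\deg\pi_Q$.

If $R=Q$, then $e_Q$ is the map to the quotient of weight $\mu_Q$, on which $\Pi$ acts by $\pi_Q(s)$. This gives (1).

If $\pi_Q(s)\ne0$, the eigenvalue of $\Theta$ on the piece of weight $\mu_Q$ does not occur in the other pieces. That piece is then a direct summand, and $e_Q\circ\Pi$ is surjective with the same kernel as $\Pi$. For generic $s$, the isomorphism $J_{R'|R}(s)\otimes1$ commutes with $\Theta$, so it descends to an isomorphism $I_R(s+\mu_Q)\to I_{R'}(s+\mu_Q)$. By irreducibility this is a multiple of $J_{R'|R}(s+\mu_Q)$. Evaluating on $f\otimes q$ gives (2).

To compute the symbol, we replace $\Theta$ in \eqref{casimir} by the action of $2\xi_s(g)$ on $W$. In the induced model this becomes the action of $2\eta=2\Ad(n)s$. Since $s$ acts on $W_\mu$ by $\beta(s,\mu)$, the top part of $\Pi$ becomes $\pi_Q^{\rm top}(s)\,n\circ\pr_{\mu_Q}\circ n^{-1}$, where $\pr_{\mu_Q}$ is the projection to $W_{\mu_Q}$. The element $n\in N_R$ does not change the $\mu_Q$-component of a vector of weight $\mu_Q$. The symbol is therefore $\pi_Q^{\rm top}(s)e_Q(n^{-1}gq)$, which is (3).
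\end{proof}

In a product of the operators $D_Q$, each factor will be taken at the parameter of the space to which it is applied.

\subsection{Continuation and functional equation}
Let $P$ be admissible and satisfy Assumption \ref{finite}. Let $\mathcal C$ be the set of parabolics linked to it. By Proposition \ref{linked}, $\mathcal C$ is stable under taking opposites. For $Q,R\in\mathcal C$, Propositions \ref{linked}(1) and \ref{translation}(3) show that the symbol of $D_Q^R$ is nowhere zero on $G_R^\circ$ when $s$ is generic. By Lemma \ref{bfunction} we conclude:
\begin{equation}\label{invertible}
\text{the $b$-function of $D_Q^R$ is generically invertible for all $Q,R\in\mathcal C$.}
\end{equation}

The operator $D_{\bar P}$ shifts $s$ by $4\rho_P$. If $b_n$ is the $b$-function of its $n$-th power, then
\[
z_{P,s}(\ell)=z_{P,s+4n\rho}(b_n(s)^{-1}\ell)\circ D_{\bar P}^n .
\]
This continues $z_{P,s}$ meromorphically to all $s$. For generic $s$ the form $z_{P,s}(\ell)$ is continuous and $H^+$-invariant, it is given by the integral on $I_P^c(s)$, and \eqref{bid} holds. In particular $z_{P,s}$ is injective.

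\begin{theorem}\label{localFE}
For $Q\in\mathcal C$ there is a meromorphic, generically invertible $\gamma_{Q|P}(s):\LL_Q\to\LL_P$ such that
\[
z_{Q,s}(\ell)\circ J_{Q|P}(s)=z_{P,s}(\gamma_{Q|P}(s)\ell).
\]
\end{theorem}

\begin{proof}
Let $s$ be generic. By reciprocity, there is a unique linear map $\gamma_{Q|P}(s)$ for which the identity holds on $I_P^c(s)$. The difference $e$ of the two sides belongs to the finite-dimensional space
\[
\mathcal E=z_{P,s}(\LL_P)+z_{Q,s}(\LL_Q)\circ J_{Q|P}(s).
\]
Consider the endomorphism $D_P^nD_{\bar P}^n$ of $I_P(s)$. By \eqref{invertible} and Proposition \ref{translation}(2), composition with it maps each of the two summands onto itself. It is therefore bijective on $\mathcal E$.

The form $e$ is continuous for a seminorm involving derivatives of some order $m$. If $n>m$ and $f$ is a multiple of $F_P^n$ by a smooth section, then $\theta_rf\to f$ in that seminorm, so $e(f)=0$. By Proposition \ref{translation}(1), $e\circ D_P^nD_{\bar P}^n=0$. Hence $e=0$.

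The map $\gamma_{Q|P}(s)$ is injective, and so bijective. The $K_\infty$-finite vectors are dense, so finitely many of them give coordinates on $z_{P,s}(\LL_P)$ for generic $s$. Cramer's rule now shows that $\gamma_{Q|P}$ is meromorphic.
\end{proof}

\section{Periods of Eisenstein series}

We use the following facts about Eisenstein series \cite{MW,La,BL}. For $K_\infty$-finite $\Phi$, the sum $E_P(g,\Phi,s)=\sum_{\gamma\in P(\QQ)\bs G(\QQ)}\Phi(\gamma g)$ converges for sufficiently $P$-positive $s$. It extends meromorphically, as does $M_{Q|P}(s)\Phi$, and
\begin{equation}\label{langlands}
E_P(\Phi,s)=E_Q(M_{Q|P}(s)\Phi,s).
\end{equation}
Near any point there is a holomorphic $d(s)\not\equiv0$ such that $d(s)E_P$ is holomorphic. Its derivatives by all $u\in U(\gf)$ are $O_u(\|g\|^C)$, uniformly in $s$, with $C$ independent of $u$.

\subsection{Proof of the functional equation}\label{ssproof}

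Let $\Phi(s)$ be a meromorphic family in a finite-dimensional space of $K_\infty$-finite vectors. We say that it is \emph{clean for $R$} if $M_{R|P}(s)\Phi(s)$ vanishes at all $g\in G(\AA)$ with $F_R(g_\infty)=0$. In that case \eqref{langlands} gives, for $h\in H(\AA)$ and sufficiently $R$-positive $s$ away from the poles,
\begin{equation}\label{clean}
E_P(h,\Phi(s),s)=\sum_{\gamma\in R(\QQ)\bs G_R^\circ(\QQ)}\big(M_{R|P}(s)\Phi(s)\big)(\gamma h).
\end{equation}

\begin{proposition}\label{integrable}
If $\Phi(s)$ is clean for $P$ and for $\bar P$, then $E_P(\Phi(s),s)$ is integrable over $\Gamma\bs H^+$ away from its poles, and the integral is meromorphic on $\af^*_{M,\CC}$.
\end{proposition}

We postpone the proof to \S\ref{ssexponents}, and deduce the main theorems.

\begin{proof}[Proof of Theorem \ref{series} and of Theorem \ref{main}(2), (3)]
Write $\mathcal C=\{Q_1,\dots,Q_a\}$, and let $m$ bound the degrees of the operators $D_{Q_j}$. Choose integers $n_j>m(n_1+\dots+n_{j-1})$, with $n_1=1$, and put
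\[
\Xi=D_{Q_1}^{n_1}\cdots D_{Q_a}^{n_a}\,D_{\bar Q_1}^{n_1}\cdots D_{\bar Q_a}^{n_a}.
\]
The shifts cancel, so $\Xi$ is an endomorphism of each $I_R(s)$. By \eqref{invertible}, its $b$-function $b(s)$ on $\LL_P$ is generically invertible.

Let $R=Q_j$. On $I_R(s)$, the factor $D_{Q_j}^{n_j}$ is multiplication by a scalar times $F_R^{n_j}$. The factors to its left form a differential operator of order less than $n_j$. Hence every section in the image of $\Xi$ vanishes where $F_R=0$. By Proposition \ref{translation}(2) and continuity in $s$, the same is true of $J_{R|P}(s)\Xi f$ for $f\in I_P(s)$.

Let $f$ be $K_\infty$-finite. Then $\Xi f$ is a polynomial in $s$, with values in a finite-dimensional space of $K_\infty$-finite vectors. We have just seen that $\Phi(s)=\Xi f\otimes\varphi$ is clean for every $R\in\mathcal C$. By Proposition \ref{integrable},
\[
\mathcal Z(f,s)=\int_{\Gamma\bs H^+}E_P(h,\Xi f\otimes\varphi,s)\,dh
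\]
is meromorphic everywhere. For sufficiently $P$-positive $s$, equations \eqref{clean}, \eqref{factor} and \eqref{bid} give
\begin{equation}\label{sideP}
\mathcal Z(f,s)=z_{P,s}\big(b(s)\zeta_P(\varphi,s)\big)(f).
\end{equation}
Finitely many $f$ give coordinates on $z_{P,s}(\LL_P)$. Hence $\zeta_P$ extends meromorphically, and by \eqref{factor} so does $Z_P$. The same applies to every $Q\in\mathcal C$.

For generic, sufficiently $Q$-positive $s$, we use instead \eqref{clean} with $R=Q$, followed by Theorem \ref{localFE}:
\begin{align*}
\mathcal Z(f,s)&=z_{Q,s}\big(\zeta_Q(M^\fin_{Q|P}(s)\varphi,s)\big)\big(J_{Q|P}(s)\Xi f\big)\\
&=z_{P,s}\big(b(s)\gamma_{Q|P}(s)\zeta_Q(M^\fin_{Q|P}(s)\varphi,s)\big)(f).
\end{align*}
This identity and \eqref{sideP} persist under meromorphic continuation. Comparing them, and cancelling $z_{P,s}$ and $b(s)$, gives the functional equation of Theorem \ref{series}. Together with Theorem \ref{localFE} and \eqref{factor}, it gives \eqref{introFE}.
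\end{proof}

\subsection{Proof of Proposition \ref{integrable}: exponents along $H$}\label{ssexponents}

We need an elementary lemma. Write $\partial_i=\partial/\partial t_i$ and $|t|=\sum t_i$.

\begin{lemma}\label{ode}
Let $p_1,\dots,p_l$ be monic polynomials whose roots have real part less than $-\epsilon<0$. Let $u$ be smooth on $[0,\infty)^l$. Suppose that for some $C$, every derivative of $u$ is $O(e^{C|t|})$, and every derivative of $p_i(\partial_i)u$ is $O(e^{C|t|-Tt_i})$ for all $i$ and $T$. Then $u=O(e^{-\epsilon|t|})$, with a constant controlled by finitely many of the given constants.
\end{lemma}

\begin{proof}
Multiplying $p_i$ by a linear factor, we may assume that its degree is positive. By variation of constants, a function $v$ of one variable satisfies
\[
v(t)=\sum_{k<\deg p_i}g_{ik}(t)\,v^{(k)}(0)+\int_0^tg_i(t-t')\,(p_i(\partial)v)(t')\,dt',
\]
where the $g_{ik}$ and $g_i$ are $O(e^{-\epsilon t})$. Apply this in each variable. Then $u$ is a finite sum of terms, each attached to a subset $I\subset\{1,\dots,l\}$. Such a term is the product of $\prod_{i\notin I}g_{ik_i}(t_i)$ with the convolution of $\prod_{i\in I}g_i$ and the function
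\[
\Big(\prod_{i\notin I}\partial_i^{k_i}\prod_{i\in I}p_i(\partial_i)\,u\Big)\Big|_{t_i=0\ (i\notin I)} .
\]
This function is $O(e^{C|t|-Tt_i})$ for each $i\in I$ and each $T$. Taking for $t_i$ the largest coordinate, we see that it decays faster than any exponential. Each term is therefore $O(e^{-\epsilon|t|})$.
\end{proof}

Put $\phi_s=E_P(\Phi(s),s)$. Cover $\af$ by finitely many simplicial cones, each spanned by cocharacters $\lambda_1,\dots,\lambda_l$ forming a basis of $\af$, on which every weight of $A$ in $\gf$ has constant sign. Fix one cone and write $\lambda(t)=\sum t_i\lambda_i$. Let $\phi_{s,i}$ be the constant term of $\phi_s$ along the parabolic subgroup of $G$ on whose Lie algebra $\lambda_i$ has non-negative weights. For $\omega\in\Omega$ put
\[
u_s(t)=e^{-\delta(\lambda(t))}\phi_s(e^{\lambda(t)}\omega),\qquad
v_{s,i}(t)=e^{-\delta(\lambda(t))}\phi_{s,i}(e^{\lambda(t)}\omega).
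\]

The cone lies in a closed Weyl chamber of a maximal split torus of $G$. The roots in the unipotent radical of the $i$-th parabolic are at least $t_i$ on $\lambda(t)$. A function of uniform moderate growth differs from its constant term by its growth bound times an arbitrary negative power of the smallest such root \cite[I.2.10]{MW}. Therefore
\begin{equation}\label{approx}
u_s=O(e^{C|t|}),\qquad u_s-v_{s,i}=O(e^{C|t|-Tt_i})\quad\text{for all }T.
\end{equation}
The same bounds hold for all $t$-derivatives, since these are right derivatives of $\phi_s$ by bounded families in $U(\gf)$. They are uniform in $\omega$, and locally uniform in $s$ after multiplication by a local denominator $d(s)$.

The form $\phi_s$ has infinitesimal character $\Lambda_\sigma+s$, where $\Lambda_\sigma$ is that of $\sigma_\infty$. By the Harish-Chandra isomorphism, $v_{s,i}$ is killed by $\prod_w(\partial_i-e_w(s))$. Here $w$ runs over the complex Weyl group, and
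\[
e_w(s)=\langle w(\Lambda_\sigma+s),\lambda_i\rangle+\text{constant}
\]
is an affine function of $s$ whose linear part is real on $\af_M^*$. Fix $\omega$ and the $t_j$ with $j\ne i$. Away from the hyperplanes on which two distinct functions $e_w$ agree, we have
\[
v_{s,i}=\sum_{e}c_e(s,t_i)\exp(e(s)t_i).
\]
The sum is over the distinct functions $e=e_w$, and $c_e$ is a polynomial in $t_i$ of degree less than the multiplicity of $e$. Its coefficients are meromorphic on all of $\af^*_{M,\CC}$, being determined by the derivatives of $v_{s,i}$ at $t_i=0$.

We claim that \emph{$c_e$ vanishes identically unless $e$ is a constant with negative real part}. Suppose that $s$ is sufficiently $P$-positive or sufficiently $\bar P$-positive, and not a pole. By \eqref{clean} and Proposition \ref{decay}, $u_s\to0$ as $t_i\to\infty$. By \eqref{approx}, $v_{s,i}\to0$ as well, so $c_e(s,\cdot)=0$ whenever $\Re e(s)\ge0$. This settles the case where $e$ is constant.

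If $e$ is not constant, its linear part is non-zero at some real $s_1$ close to $\rho_P$. For large $t>0$ the point $ts_1$ is sufficiently $P$-positive and $-ts_1$ is sufficiently $\bar P$-positive, and $\Re e$ is positive at one of them. Thus $c_e$ vanishes on an open set, and the claim follows.

Let $p_i(X)=\prod(X-e_w)$, the product being over those $w$ for which $e_w$ is a constant with negative real part. This polynomial does not depend on $s$, $\omega$ or $t$, and the claim gives $p_i(\partial_i)v_{s,i}=0$. By \eqref{approx}, Lemma \ref{ode} applies to $d(s)u_s$. Hence $d(s)u_s=O(e^{-\epsilon|t|})$, uniformly in $\omega$ and locally uniformly in $s$. By \eqref{siegel}, the integral of $d(s)\phi_s$ converges locally uniformly, and so is holomorphic. \qed

\section{Integral orbits on invariant quadrics}

\subsection{Binary quartic forms}
For $f=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$ put
\[
I=12ae-3bd+c^2,\qquad J=72ace+9bcd-27ad^2-27b^2e-2c^3 .
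\]
The group $H=\PGL_2$ acts on quartic forms by substitution, twisted by $\det^{-2}$, and preserves $I$ and $J$. The forms with $I=0$ govern $2$-descent on elliptic curves of $j$-invariant zero, and their orbits have been counted by the circle method \cite{Ru,ABS}.

\begin{corollary}
The series
\[
\mathcal S(z)=\sum_{f}\frac{1}{|\operatorname{Stab}(f)|}\,|J(f)|^{-z},
\]
taken over the $\PGL_2(\ZZ)$-classes of integral binary quartic forms with $I(f)=0$ and $J(f)\ne0$, converges for large $\Re z$ and extends meromorphically to $\CC$. Up to a constant, $\mathcal S(z)/\zeta(3z)$ is the sum of the components of a vector \eqref{dirichlet}, whose functional equation relates $z$ to $1-z$.
\end{corollary}

\begin{proof}
Let $G=\SO(I)$, and let $P$ be the stabilizer of the line through $v_0=x^4$. Then $Y_P$ is the three-dimensional quadric $I=0$. The locus $J\ne0$ is an $H$-orbit with stabilizer of order $12$, so $P$ is admissible. The character $-2\rho$ is three times the character of $P$ on $v_0$. Hence $F_P(g)$ is a multiple of $J(v_0g)^2$.

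Take $\sigma$ trivial and $s=(2z-1)\rho$. Take $\varphi(g)=\|v_0g\|_\fin^{-3z}$, for the norm given by the lattice of integral forms. This is a finite combination of fixed vectors with entire coefficients. Up to a factor $C^z$ with $C>0$, which we absorb into $\varphi$, the term $\varphi(\gamma)\Delta^{s+\rho}(\gamma)$ is $|J(f)|^{-z}$, where $f$ is a primitive integral multiple of $v_0\gamma$. So $\sum_i\zeta_{P,i}$ is a constant times the series over primitive forms, which is $\mathcal S(z)/\zeta(3z)$.

Now apply Theorem \ref{series} with $Q=\bar P$. This parabolic is conjugate to $P$ by an element which sends $s$ to $-s$, that is, $z$ to $1-z$.
\end{proof}

Here $G$ is $\SO_5$, and $H$ is not spherical, since $\dim H$ is less than the dimension of the full flag variety. The example is thus outside both the linear and the symmetric theory.

\subsection{Pairs of binary cubic forms}
The group $\SL_2\times\SL_2$ acts on pairs of binary cubic forms, with invariants $A_1$ and $A_3$ of degrees $2$ and $6$. On the six-dimensional quadric $A_1=0$, the points with $A_3\ne0$ have finite stabilizers \cite{BH,ABS}, so they form an open orbit. The preceding proof applies with $G=\SO(A_1)$. It shows that the weighted series $\sum|A_3|^{-z}$, over the classes of integral pairs with $A_1=0$ and $A_3\ne0$, is meromorphic on $\CC$, again with a functional equation relating $z$ to $1-z$.

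\section{A remark on unlinked parabolics}\label{secunlinked}

It remains to prove Theorem \ref{main}(4). The obstruction to a functional equation is archimedean.

\subsection{Separation by invariant differential operators}

\begin{proposition}\label{separate}
Let $P$ and $Q$ be admissible and satisfy Assumption \ref{finite}. If they are not linked, then for generic $s$
\[
z_{P,s}(\LL_P)\cap\big(z_{Q,s}(\LL_Q)\circ J_{Q|P}(s)\big)=0 .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{linked} there is a nonsingular $s$ such that $\OO_P(s)$ is closed and differs from $\OO_Q(s)$. The two orbits have the same dimension, so the first is disjoint from the closure of the second. Since $H$ is reductive, some $H$-invariant polynomial $u$ on $\gf$ separates them, and we may take it homogeneous, of degree $m$. Its values $u_P(s)$ and $u_Q(s)$ on the two orbits are then distinct homogeneous polynomials in $s$.

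The symmetrization of $u$ lies in $U(\gf)^H$. It is an invariant operator of degree $m$ on both $I_P(s)$ and $I_Q(s)$, and it commutes with $J_{Q|P}(s)$. By Lemma \ref{bfunction}, its $b$-functions on $\LL_P$ and $\LL_Q$ are the scalars $u_P(s)$ and $u_Q(s)$, up to terms of lower degree. If both spaces are non-zero, the resultant of the two characteristic polynomials has a power of $u_P-u_Q$ as its leading term, up to sign. So for generic $s$ this operator has disjoint spectra on the two spaces of the statement.
\end{proof}

By \eqref{factor}, the two sides of \eqref{introFE}, as forms in $f$, belong to these two spaces. This proves Theorem \ref{main}(4). The argument equally excludes any identity in which $M^\fin_{Q|P}(s)$ is replaced by another operator. Note that $Z_P$ is not identically zero when $\sigma$ is trivial, by positivity.

\begin{example}
Let $G=\SL_3$, let $H=\SL_2$ be the upper left block, and let $M$ be the diagonal torus. A flag is given by a vector and a covector. It lies in the open orbit when both have non-zero third coordinate, and its stabilizer is then trivial. All six Borel subgroups in $\PM$ are therefore admissible.

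The space $\hh^\perp$ consists of the traceless matrices whose upper left block is a scalar $a$. Such a matrix has an eigenvector and an eigencovector, both with eigenvalue $a$ and with third coordinate zero. So if a flag of eigenspaces of a matrix with distinct eigenvalues lies in the open orbit, then $a$ is the middle eigenvalue for that flag. Hence each Borel subgroup is linked only to itself and to its opposite. Of the six functional equations of the Eisenstein series, exactly two are inherited by the zeta integral.
\end{example}

\end{document}
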